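\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}[1]{|#1|_{\mathbb T}}
\numberwithin{equation}{section}

\begin{document}

\title{Hankel determinants at a hard edge and the return probability
of a domain wall in the XXZ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the decay of the probability $\mathcal R(t)$ that the XXZ spin
chain with anisotropy $\Delta=\cos\gamma$, started from a domain wall, is found
in the same state at time $t$. If $\gamma/\pi\in(0,1)$ is rational, the decay
is Gaussian, with a rate that depends on the denominator. If $\gamma/\pi$ is
irrational, the lower and upper exponential rates are $\sin\gamma$ and
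$(1+\beta/2)\sin\gamma$, where $\beta$ measures how well $\gamma/\pi$ is
approximated by rationals. For $\Delta=\pm1$ we obtain
$\ln\mathcal R(t)\sim-\zeta(3/2)\sqrt{t/\pi}$. This proves, at leading order,
the nowhere continuous decay predicted by St\'ephan in 2017, and identifies the
exceptional null set on which the predicted rate fails. The proofs rest on
estimates for Hankel determinants of perturbed Meixner and Laguerre weights
that are uniform in the matrix size.
\end{abstract}

\section{Introduction and statement of results}

Let $H$ be the Hamiltonian of the spin-$\frac12$ XXZ chain on $\mathbb Z$,
\begin{equation}
H=\sum_{x}H_x,\qquad
H_x=S^1_xS^1_{x+1}+S^2_xS^2_{x+1}+\Delta\bigl(S^3_xS^3_{x+1}-\tfrac14\bigr),
\end{equation}
where $2S^1,2S^2,2S^3$ are the Pauli matrices and $\Delta=\cos\gamma$,
$0\le\gamma\le\pi$. Let $\Psi$ be the domain wall state, with spins up at
$x\le0$ and down at $x\ge1$. We study the return amplitude and the return
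probability
\begin{equation}
\mathcal A(t)=\langle\Psi,e^{itH}\Psi\rangle,\qquad
\mathcal R(t)=|\mathcal A(t)|^2,\qquad t>0 .
\end{equation}

The amplitude is a limit of Hankel determinants. For a complex measure $\nu$
on $[0,\infty)$ and $\ep>0$, put
\begin{equation}
D_n[\nu;\ep]=\det\Bigl(\int x^{j+k}e^{-\ep x}\,d\nu(x)\Bigr)_{j,k=0}^{n-1}.
\end{equation}
For $0<\gamma<\pi$, let $q=e^{2i\gamma}$ and
\begin{equation}\label{Zn}
\nu_\gamma=\sum_{l\ge1}(1-q^l)\,\delta_l,\qquad
Z_n(\ep)=\frac{(2\sinh\frac\ep2)^{n^2}}{\prod_{k<n}k!^2}\,D_n[\nu_\gamma;\ep].
\end{equation}
Then
\begin{equation}\label{limit}
\mathcal A(t)=\lim_{n\to\infty}Z_n(s/n),\qquad s=t\sin\gamma ;
\end{equation}
see Lemma \ref{lem-trotter}. Here $Z_n$ is a partition function of the
six-vertex model with domain wall boundary conditions.

The connection with the six-vertex model was made by St\'ephan \cite{St}, who
used it to write $\mathcal A(t)$ as a Fredholm determinant. From non-rigorous
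asymptotic arguments and numerical evaluation he predicted that the decay of
$\mathcal R(t)$ is nowhere continuous in $\Delta\in(-1,1)$: it should be
Gaussian when $q$ is a root of unity, and exponential otherwise. For
$\Delta=\pm1$ he predicted a decay like $t^{1/2}e^{-\zeta(3/2)\sqrt{t/\pi}}$.
A similar dependence on the arithmetic of $\gamma$ appears in the lower bounds
of Prosen and Ilievski for the spin Drude weight \cite{PI}, and in the
hydrodynamic description of the melting domain wall \cite{CDV}. Exact formulas
for other observables of this evolution are given in \cite{STW}. At the free
fermion point $\Delta=0$ one has $\mathcal R(t)=e^{-t^2/4}$. We know of no
proof of St\'ephan's predictions for any other value of $\Delta$.

Much more is known when the weight is positive. Zinn-Justin \cite{ZJ} related
the six-vertex partition function to orthogonal polynomials, and its
asymptotics were established by Bleher and his coauthors; see, e.g.,
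\cite{BF,BL,BB}. In particular, $\zeta(3/2)$ occurs in \cite{BL}, and
\cite{BB} treats a double scaling limit at $\Delta=1$ that corresponds to
imaginary time. For $0<q<1$, determinants of the type \eqref{limit} describe
the asymmetric exclusion process \cite{BO}, and related multiplicative averages
are analyzed in \cite{CMR}. These results do not cover real time. There the
factor $1-q^l$ is complex, has no limit as $l\to\infty$, and vanishes or nearly
vanishes at infinitely many points.

The uniform form of our estimates is modeled on the work of Xu, Dai and Zhao \cite{XDZ} on the Laguerre
weight perturbed by $e^{-t/x}$. Building on Chen and Its \cite{CI}, they
express logarithmic derivatives of the Hankel determinant through data at the
origin. They estimate these data uniformly, in terms of the hard edge variable
$2nt$, and integrate from the classical determinant. In \eqref{limit} the hard
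edge variable is $s=n\ep$, and $n$ tends to infinity before $s$ does, so such
uniformity is exactly what is required. Where \cite{XDZ} uses steepest descent
analysis, we use operator inequalities, which only use that the real
part of the weight is nonnegative.

\subsection{Statement of results}

We begin with roots of unity.

\begin{thm}\label{thm1}
Let $\gamma/\pi\in(0,1)$ be a fraction with denominator $m$ in lowest terms,
and let $h=m/(m-1)$. Then
\begin{equation}\label{uniform}
\ln|Z_n(\ep)|=-n^2\ln\frac{\sinh(h\ep/2)}{h\sinh(\ep/2)}+O(n\ep),
\end{equation}
uniformly for $\ep\in(0,1]$ and $n\ep\ge1$. Consequently, as $t\to\infty$,
\begin{equation}\label{gauss}
\ln\mathcal R(t)=-\frac{2m-1}{12(m-1)^2}\,t^2\sin^2\gamma+O(t).
\end{equation}
\end{thm}

For irrational $\alpha$, let $m_1<m_2<\cdots$ be the denominators of the
convergents of its continued fraction, and put
\begin{equation}
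\beta(\alpha)=\limsup_{j\to\infty}\frac{\ln m_{j+1}}{m_j}\in[0,\infty].
\end{equation}

\begin{thm}\label{thm2}
Let $\alpha=\gamma/\pi\in(0,1)$ be irrational. Then
\begin{equation}
\limsup_{t\to\infty}\frac{\ln\mathcal R(t)}{t}=-\sin\gamma,\qquad
\liminf_{t\to\infty}\frac{\ln\mathcal R(t)}{t}
=-\Bigl(1+\frac{\beta(\alpha)}2\Bigr)\sin\gamma .
\end{equation}
\end{thm}

\begin{rmk}
Thus $\ln\mathcal R(t)\sim-t\sin\gamma$ if and only if $\beta(\alpha)=0$. This
holds for almost every $\alpha$ and for every algebraic irrational. On the
dense set where $\beta(\alpha)>0$ there is no exponential rate. Informally,
$\beta$ enters because the determinant contains the product
$\prod_{l\le s/4}(1-q^l)$. The sensitivity of such products to rational
approximation is classical; see \cite{DLPS}.
\end{rmk}

The last theorem concerns the isotropic chain.

\begin{thm}\label{thm3}
For $\Delta=\pm1$, as $t\to\infty$,
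\begin{equation}
\ln\mathcal R(t)=-\zeta(3/2)\sqrt{t/\pi}\,\bigl(1+o(1)\bigr).
\end{equation}
\end{thm}

\begin{cor}
The decay exponent $\lim_{t\to\infty}\ln|\ln\mathcal R(t)|/\ln t$ equals $2$ on
a dense set of $\Delta\in(-1,1)$, equals $1$ for almost every
$\Delta\in(-1,1)$, and equals $\frac12$ at $\Delta=\pm1$. In particular, it is
nowhere continuous.
\end{cor}

\begin{proof}
Combine the three theorems with the fact that $\beta=0$ almost everywhere.
\end{proof}

\begin{rmk}
For $\mathcal R(t)$ we prove the leading terms only. Lower order corrections,
such as the factor $t^{1/2}$ predicted at $\Delta=\pm1$, are not obtained here.
\end{rmk}

Section \ref{sec2} derives the determinant formulas and two identities at the
origin. Section \ref{sec3} contains the uniform estimates. Theorems
\ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec4},
\ref{sec5} and \ref{sec6}. Positive constants $c,C$ may change from line to
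line and may depend on $\gamma$, but never on $n$ or $\ep$. Inner products are
linear in the second argument. We write $\sigma_1(X)\ge\sigma_2(X)\ge\cdots$
for the singular values of $X$, and $\|X\|_1$ for their sum.

\section{Hankel determinants for the return amplitude}\label{sec2}

The spin configurations obtained from $\Psi$ by finitely many exchanges of
neighbors are labeled by Young diagrams. They form an orthonormal basis of our
Hilbert space. A diagram with $k$ boxes has $O(\sqrt k)$ pairs of antiparallel
neighbors, $H_x$ annihilates parallel spins, and $H$ changes $k$ by at most
one. Hence every basis vector is an analytic vector, and $H$ is essentially
self-adjoint on their span.

We use the following form of the Izergin--Korepin formula.

\begin{lem}[\cite{ICK}]\label{lem-ik}
The partition function of the six-vertex model on the $n\times n$ grid with
domain wall boundary conditions and weights $a=\sin(u+\gamma)$, $b=\sin u$,
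$c=\sin\gamma$ is
\[
\frac{(ab)^{n^2}}{\prod_{k<n}k!^2}\det\bigl(\phi^{(j+k)}(u)\bigr)_{j,k=0}^{n-1},
\qquad \phi(u)=\cot u-\cot(u+\gamma).
\]
\end{lem}

The next lemma is St\'ephan's Hamiltonian limit \cite{St}, in the form that we
need.

\begin{lem}\label{lem-trotter}
Formula \eqref{limit} holds for $0<\gamma<\pi$. For $\Delta=1$,
\begin{equation}\label{limit1}
\mathcal A(t)=\lim_{n\to\infty}
\frac{D_n[(1-e^{-\kappa x})dx;1/n]}{D_n[dx;1/n]},\qquad \kappa=-\frac{2i}t .
\end{equation}
\end{lem}

\begin{proof}
Let $\tau>0$, $\ep=\tau\sin\gamma$ and $u=i\ep/2$. Let $W_x$ act on the spins
at $x,x+1$ as the identity if they are parallel, and as
$a^{-1}\left(\begin{smallmatrix}c&b\\b&c\end{smallmatrix}\right)$ on the two
antiparallel states. The eigenvalues of this block are
\[
\frac{\cos\frac{\gamma-u}2}{\cos\frac{\gamma+u}2}\quad\text{and}\quad
\frac{\sin\frac{\gamma-u}2}{\sin\frac{\gamma+u}2},
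\]
so $W_x$ is unitary. Also $W_x=1+i\tau H_x+O(\tau^2)$. The unitary operator
$W(\tau)=\prod_{x\text{ even}}W_x\prod_{x\text{ odd}}W_x$ therefore satisfies
$W'(0)=iH$ on basis vectors. By Chernoff's product formula \cite{Ch},
$W(t/n)^n\to e^{itH}$ strongly.

Expand $\langle\Psi,W(\tau)^n\Psi\rangle$ as a sum over spin histories. The
first layer of gates fixes $\Psi$. In the $j$-th of the other $2n-1$ layers,
all gates except the central $\min(j,2n-j)$ have parallel incoming or parallel
outgoing spins, and contribute $1$. The central gates form a rotated $n\times n$
grid with domain wall boundary conditions and weights $1,b/a,c/a$. Since
\[
\phi(u)=-2i\sum_{l\ge1}(1-q^l)e^{2iul},
\]
Lemma \ref{lem-ik} gives $\langle\Psi,W(\tau)^n\Psi\rangle=Z_n(\ep)$. This
proves \eqref{limit}.

The monic Meixner polynomials for the weight $\xi^j$, $j\ge0$, have squared
norms $k!^2\xi^k(1-\xi)^{-2k-1}$. Hence, for every $h>0$,
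\begin{equation}\label{meixner}
D_n\Bigl[h\sum_{k\ge0}\delta_{1+hk};\ep\Bigr]
=e^{(h/2-1)n\ep}\Bigl(\frac h{2\sinh(h\ep/2)}\Bigr)^{n^2}\prod_{k<n}k!^2 .
\end{equation}
Taking $h=1$, we get
\begin{equation}\label{ratio}
Z_n(\ep)=e^{-n\ep/2}\,D_n[\nu_\gamma;\ep]\Big/D_n\Bigl[\sum_{l\ge1}\delta_l;\ep\Bigr].
\end{equation}
Now let $\gamma\to0$ with $n$ and $\tau=t/n$ fixed. The gates tend to unitary
gates with the same properties for $\Delta=1$. In the variable $x=t\gamma l$
the moments in \eqref{ratio} are Riemann sums, and the ratio tends to the one
in \eqref{limit1}.
\end{proof}

We rewrite these ratios in terms of operators. Let $\mathbb N=\{1,2,\dots\}$,
$s=n\ep$, $r=e^{-\ep/2}$, and
\begin{equation}
K=\{l\mapsto r^lp(l):\ p\text{ a polynomial},\ \deg p<n\}\subset\ell^2(\mathbb N).
\end{equation}
Let $P$ be the orthogonal projection onto $K$, and let $U=Pq^lP$, regarded as
an operator on $K$. It is a contraction, and \eqref{ratio} reads
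\begin{equation}\label{ZF}
Z_n(\ep)=e^{-s/2}F(1),\qquad F(z)=\det(1-zU).
\end{equation}
In the same way, let $P_n$ be the orthogonal projection of $L^2(0,\infty)$ onto
$\{p(x)e^{-x/2n}:\deg p<n\}$, and let $U_n=P_ne^{-\kappa x}P_n$. The ratio in
\eqref{limit1} is $F_n(1)$, where $F_n(z)=\det(1-zU_n)$.

The following identities express the variation of $F$ and $F_n$ through the
reproducing kernel at the origin. They play the role of \cite[Lemma 2]{XDZ}.

\begin{lem}\label{lem-origin}
\textup{(a)} Let $v\in K$ represent the functional $r^lp(l)\mapsto p(0)$. Then
$\|v\|^2=e^s-1$ and, for $|z|<1$,
\begin{equation}\label{shift}
\frac{F(z)}{F(qz)}=e^{-s}\bigl(1+(1-qz)\langle v,(1-qzU)^{-1}v\rangle\bigr).
\end{equation}
In particular, $|1-q^k|\,|\tr U^k|\le2\pi k$ for all $k\ge1$.

\textup{(b)} Let $e_n$ represent the functional $f\mapsto f(0)$ on the range of
$P_n$. Then $\|e_n\|=1$ and, for $|z|<1$,
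\begin{equation}\label{diff}
\kappa z\frac d{dz}\ln F_n(z)=(1-z)\langle e_n,(1-zU_n)^{-1}e_n\rangle-1 .
\end{equation}
In particular,
\begin{equation}\label{series}
F_n(1)=\exp\Bigl(-\frac1\kappa\sum_{k\ge1}
\frac{1-\langle e_n,U_n^ke_n\rangle}{k(k+1)}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
(a) The shift $Tf(l)=f(l+1)$ maps $K$ onto itself, with $\det T=r^n=e^{-s/2}$.
Separating the term $l=1$, we have
\[
\langle g,(1-zU)f\rangle=(1-qz)\overline{g(1)}f(1)+\langle Tg,(1-qzU)Tf\rangle .
\]
Thus $(T^{-1})^*(1-zU)T^{-1}=1-qzU+(1-qz)vv^*$. Taking determinants gives
\eqref{shift}, and $z=0$ gives $\|v\|^2$.

Since $\re(1-X)^{-1}\ge\frac12$ for $\|X\|<1$, the right side of \eqref{shift}
is $1-qz$ times a function with positive real part. So
\[
\ln\frac{F(z)}{F(qz)}=-\sum_{k\ge1}(1-q^k)\tr U^k\,\frac{z^k}k
\]
has imaginary part in $(-\pi,\pi)$, and its Taylor coefficients are at most
$2\pi$ in modulus.

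(b) The operator $\partial=d/dx$ preserves the range of $P_n$ and has trace
$-\frac12$ there. With $Q=1-zU_n$, integration by parts gives
\[
\partial^*Q+Q\partial=-(1-z)e_ne_n^*-\kappa zU_n .
\]
Multiply by $Q^{-1}$ and take the trace. This yields \eqref{diff}, and $z=0$
gives $\|e_n\|=1$. With $g_k=1-\langle e_n,U_n^ke_n\rangle$, the right side of
\eqref{diff} is $-(1-z)\sum_{k\ge1}g_kz^k$. Since $|g_k|\le2$, we may divide by
$z$ and integrate termwise over $(0,1)$.
\end{proof}

\section{Uniform estimates at the hard edge}\label{sec3}

Let $\nabla f(l)=f(l+1)-rf(l)$, and put
\begin{equation}
\ell=n\,\frac{1-r}{1+r}=n\tanh\frac\ep4 .
\end{equation}
For $\ep\le1$ we have $s/5\le\ell\le s/4$, and $\ell\to s/4$ as $n\to\infty$
with $s$ fixed. We shall see that the elements of $K$ are essentially arbitrary
for $l<\ell$, and vary slowly for $l\gg\ell$.

\subsection{A Bernstein inequality}

\begin{lem}\label{lem-bern}
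For $f\in K$, $k\ge0$ and $L>0$,
\begin{equation}\label{bern}
\sum_{l\ge L}|\nabla^kf(l)|^2\le\Bigl(\frac{(1+r)^2\ell}L\Bigr)^k\|f\|^2
\le\Bigl(\frac sL\Bigr)^k\|f\|^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\xi=r^2$. By \cite[Section 9.10]{KLS}, the Meixner polynomials
$M_N(j;b,\xi)$ are orthogonal for the weight $(b)_j\xi^j/j!$, with squared
norms $\xi^{-N}N!/\bigl((b)_N(1-\xi)^b\bigr)$, and
\[
M_N(j+1;b,\xi)-M_N(j;b,\xi)=\frac Nb\,\frac{\xi-1}\xi\,M_{N-1}(j;b+1,\xi).
\]
The functions $f_N(l)=r^{l-1}M_N(l-1;1,\xi)$, $0\le N<n$, form an orthogonal
basis of $K$. By the formulas just quoted, the functions $\nabla^kf_N$ are
orthogonal for the weight $(l)_k=l(l+1)\cdots(l+k-1)$, and
\[
\sum_{l\ge1}(l)_k|\nabla^kf_N(l)|^2=N(N-1)\cdots(N-k+1)(1-\xi)^k\|f_N\|^2 .
\]
It remains to note that $n(1-\xi)=(1+r)^2\ell\le s$.
\end{proof}

\subsection{Oscillating perturbations}

\begin{lem}\label{lem-sv}
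Let $|\omega|=1$, $\omega\ne1$. Then
\[
\sigma_j(P\omega^lP)\le C_\omega\Bigl(\frac{1+s}j\Bigr)^2,\qquad
\|P\omega^lP\|_1\le C_\omega(1+s),
\]
where $C_\omega$ depends only on $\omega$.
\end{lem}

\begin{proof}
Let $f,g\in K$, and suppose that $f(l)=0$ for $l\le L+4$, where $L\in\mathbb N$.
The product rule $(T-r^2)(\bar gf)=\nabla\bar g\cdot Tf+r\bar g\cdot\nabla f$
and four summations by parts give
\[
(\bar\omega-r^2)^4\sum_l\omega^l\bar gf
=\sum_{l>L}\omega^l\sum_{i=0}^4\binom4i r^{4-i}\,\nabla^i\bar g\cdot T^i\nabla^{4-i}f .
\]
By \eqref{bern} the right side is at most $16(s/L)^2\|f\|\|g\|$ in modulus.
Moreover $|\bar\omega-r^2|\ge|1-\omega|/2$. We imposed $L+4$ linear conditions
on $f$, so $\sigma_{L+5}\le C_\omega(s/L)^2$. Together with $\sigma_j\le1$, this
gives both claims.
\end{proof}

\subsection{The saturated region}

\begin{lem}\label{lem-sat}
Let $0<\delta<1$. There are $k\in\mathbb N$ and $c,\ell_0>0$, depending only on
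$\delta$, such that the following holds for $\ell\ge\ell_0$.

\textup{(a)} If $l\le(1-\delta)\ell$, then the unit vector $1_{\{l\}}$
satisfies $\|(1-P)1_{\{l\}}\|\le e^{-c\ell}$.

\textup{(b)} If $E\subset\mathbb N\cap((1+\delta)\ell,\infty)$ and any two points
of $E$ are more than $k$ apart, then $\sum_{l\notin E}|f(l)|^2\ge c\|f\|^2$ for
all $f\in K$.
\end{lem}

\begin{proof}
(a) Identify $\ell^2(\mathbb N)$ with the Hardy space $H^2$ of the unit disc by
$1_{\{l\}}\mapsto z^{l-1}$. Then $K$ is the orthogonal complement of $BH^2$,
where
\[
B(z)=\Bigl(\frac{z-r}{1-rz}\Bigr)^n=\sum_{j\ge0}B_jz^j .
\]
Hence $\|(1-P)1_{\{l\}}\|^2=\sum_{j<l}|B_j|^2$. On the circle
$|z|=\rho=1-\delta$,
\[
|B|\le\Bigl(1-\frac{(1-r)(1-\rho)}{1+r\rho}\Bigr)^n\le e^{-\delta\ell}.
\]
So $\|(1-P)1_{\{l\}}\|\le(1-\delta)^{-l}e^{-\delta\ell}$. The claim follows from
$-(1-\delta)\ln(1-\delta)<\delta$.

(b) Choose $k$ with $\sqrt{k+1}\,(1+\delta/2)^{-k/2}\le\frac12$, and let
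$\ell\ge2k/\delta$. Write $f=f_E+f'$ with $f_E=f1_E$. Then $\nabla^kf_E$ is
supported in $l\ge(1+\delta/2)\ell$. Since the points of $E$ are separated,
\[
\|\nabla^kf_E\|^2=\|f_E\|^2\sum_{j=0}^k\binom kj^2r^{2j}
\ge\frac{(1+r)^{2k}}{k+1}\|f_E\|^2 .
\]
On the other hand, \eqref{bern} and $\|\nabla\|\le1+r$ give
\[
\|\nabla^kf_E\|\le(1+r)^k\bigl((1+\delta/2)^{-k/2}\|f\|+\|f'\|\bigr).
\]
Thus $\|f_E\|\le\frac12\|f\|+\sqrt{k+1}\,\|f'\|$, and
$\|f\|\le2(1+\sqrt{k+1})\|f'\|$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec4}

Throughout this section $\ep\le1$ and $s=n\ep\ge1$, and we omit $\ep$ from the
notation $D_n$. The atoms of $\nu_\gamma$ are the positive integers not
divisible by $m$. We compare them with an arithmetic progression of the same
density:
\[
\lambda_k=1+k+\Bigl\lfloor\frac k{m-1}\Bigr\rfloor,\qquad
\lambda'_k=1+hk,\qquad k\ge0 .
\]
We have $0\le\lambda'_k-\lambda_k<1$, and both sequences contain
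$\Lambda=\{1,1+m,1+2m,\dots\}$. Put
\[
M'=\lceil4me^ms\rceil,\qquad M=(m-1)M',\qquad L=\lambda_M=\lambda'_M=1+mM'.
\]
Let $\lambda''_k=\lambda_k$ for $k<M$ and $\lambda''_k=\lambda'_k$ for $k\ge M$,
and define
\[
\nu'=h\sum_k\delta_{\lambda'_k},\qquad\nu''=h\sum_k\delta_{\lambda''_k}.
\]
We shall prove that
\begin{equation}\label{two}
\ln|D_n[\nu_\gamma]|=\ln D_n[\nu'']+O(s),\qquad
\ln D_n[\nu'']=\ln D_n[\nu']+O(s).
\end{equation}

\medskip\noindent\textbf{Comparison of two norms.}
On polynomials of degree less than $n$, consider
\[
\|p\|_0^2=\sum_{y\in\Lambda}e^{-\ep y}|p(y)|^2,\qquad
\|p\|_*^2=\sum_{x\in\Lambda_*}e^{-\ep x}|p(x)|^2,
\]
where $\Lambda_*=\{L+j/(m-1):j\ge0\}$. Let $\mathsf dp(y)=p(y+m)-p(y)$. Lemma
\ref{lem-bern}, applied on $\Lambda$ with $m\ep$ in place of $\ep$, gives
\[
\sum_{y\in\Lambda,\ y\ge L}e^{-\ep y}|\mathsf d^kp(y)|^2
\le\Bigl(\frac{e^{m\ep}ms}{M'}\Bigr)^k\|p\|_0^2\le4^{-k}\|p\|_0^2 .
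\]
For $0\le\vartheta<1$, Newton's formula reads
$p(y+m\vartheta)=\sum_k\binom\vartheta k\mathsf d^kp(y)$, and
$|\binom\vartheta k|\le1$. The set $\Lambda_*$ is a union of $m(m-1)$ such
translates of $\Lambda\cap[L,\infty)$. Therefore
\begin{equation}\label{norms}
\|p\|_*^2\le4m(m-1)\|p\|_0^2 .
\end{equation}

\medskip\noindent\textbf{Deformation of the weight.}
For $0\le\theta\le1$, let $\nu_\theta=(1-\theta)\nu_\gamma+\theta\nu''$. Let
$A_\theta$ be the operator of the form
$\int\bar p_1p_2e^{-\ep x}d\nu_\theta$ with respect to the norm $\|\cdot\|_0$.
All masses of $\nu_\theta$ have nonnegative real part. At the points of
$\Lambda$, and at $\lambda_k$ with $k<M$, the real part is at least
$c_0=\min(1,1-\cos\frac{2\pi}m)$. In particular $\re A_\theta\ge c_0$, so
$\|A_\theta^{-1}\|\le1/c_0$ and
\begin{equation}\label{deform}
\frac d{d\theta}\ln D_n[\nu_\theta]=\tr\bigl(A_\theta^{-1}(A_1-A_0)\bigr).
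\end{equation}
We split $\nu''-\nu_\gamma$ at the point $L$.

An atom $x=\lambda_k<L$ contributes to \eqref{deform} a bounded multiple of
$\langle v_x,A_\theta^{-1}v_x\rangle$, where $v_x$ represents the functional
$p\mapsto e^{-\ep x/2}p(x)$. With $p=A_\theta^{-1}v_x$ we have
\[
|\langle v_x,p\rangle|\ge\re\langle p,A_\theta p\rangle
\ge c_0|\langle v_x,p\rangle|^2 ,
\]
so $|\langle v_x,p\rangle|\le1/c_0$. These atoms contribute $O(M)=O(s)$ in total.

On $[L,\infty)$, the measure $\nu''-\nu_\gamma$ is carried by $\Lambda_*$ and
has period $m$. Its mass over a period is
$h(m-1)-\sum_{l=1}^m(1-q^l)=0$. Hence its mass at $L+j/(m-1)$ is a fixed linear
combination of the sequences $\omega^j$, where $\omega^{m(m-1)}=1$ and
$\omega\ne1$. By Lemma \ref{lem-sv}, with $\ep/(m-1)$ in place of $\ep$, the
corresponding form has trace norm $O(s)$ with respect to $\|\cdot\|_*$. By
\eqref{norms} the same is true with respect to $\|\cdot\|_0$.

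Thus the right side of \eqref{deform} is $O(s)$. Integration over $\theta$
proves the first estimate in \eqref{two}.

\medskip\noindent\textbf{Displacement of the atoms.}
For $i<j$, put $d_j=\lambda'_j-\lambda_j\in[0,1)$ and note that
\[
\ln\frac{\lambda_j-\lambda_i}{\lambda'_j-\lambda'_i}
=-\frac{d_j-d_i}{h(j-i)}+O\bigl((j-i)^{-2}\bigr).
\]
For any $I\subset\{0,\dots,M-1\}$, Hilbert's inequality gives
$\bigl|\sum_{i\ne j\in I}d_j/(j-i)\bigr|\le\pi M$. Therefore, uniformly in $I$,
\begin{equation}\label{vander}
\prod_{i<j\in I}\frac{\lambda_j-\lambda_i}{\lambda'_j-\lambda'_i}=e^{O(s)} .
\end{equation}

Let $(x_k)$ and $(y_k)$ be the sequences $(\lambda'_k)$ and $(\lambda''_k)$, in
either order. By Heine's formula,
\[
D_n\Bigl[h\sum_k\delta_{x_k}\Bigr]
=h^n\sum_{|I|=n}\ \prod_{i<j\in I}(x_j-x_i)^2\prod_{i\in I}e^{-\ep x_i}.
\]
In each term, replace $x_k$ by $y_k$ if $k<M$, and by $y_{k+1}=x_k+h$ if
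$k\ge M$. This maps the terms injectively to terms of the sum for $(y_k)$.
Distances within the second group of points do not change. Distances between
the two groups increase, because the first group moves by less than $1<h$.
Distances within the first group are controlled by \eqref{vander}. The product
of exponentials is multiplied by at least $e^{-hs}$. Hence the determinant for
$(y_k)$ is at least $e^{-Cs}$ times the one for $(x_k)$. This proves the second
estimate in \eqref{two}.

Formula \eqref{uniform} now follows from \eqref{Zn}, \eqref{two} and
\eqref{meixner}. As $n\to\infty$ with $s$ fixed, its main term tends to
$-(h^2-1)s^2/24$. Since $h^2-1=(2m-1)/(m-1)^2$, formula \eqref{gauss} follows
from \eqref{limit}. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec5}

By \eqref{limit} and \eqref{ZF},
\begin{equation}\label{RF}
\ln\mathcal R(t)=-s+2\lim_{n\to\infty}\ln|F(1)| .
\end{equation}
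In this section $o(s)$ refers to $s\to\infty$ and is uniform in $n\ge s$. We
write $\beta=\beta(\alpha)$, and $\dist x$ for the distance from $x$ to
$\mathbb Z$. Let $\mu_1\le\mu_2\le\cdots\le\mu_n$ be the singular values of
$1-U$, and put
\[
\Sigma(\eta)=\sum_j\ln^+(\eta/\mu_j).
\]

\subsection{Reduction to the small singular values}

\begin{lem}\label{lem-red}
For each fixed $\eta\in(0,\frac12)$,
\[
-\Sigma(\eta)-C\eta s-o(s)\le\ln|F(1)|\le-\Sigma(\eta^2)+C\eta s+o(s),
\]
where $C$ does not depend on $\eta$.
\end{lem}

\begin{proof}
Let $\rho=1-\eta^2$. By Lemma \ref{lem-sv}, $|\tr U^k|\le Cs$ for all $k$. By
Lemma \ref{lem-origin}(a), $\tr U^k=O(1)$ for each fixed $k$, because
$q^k\ne1$. Hence
\[
\ln F(\rho)=-\sum_{k\ge1}\frac{\rho^k}k\tr U^k=o(s).
\]
It remains to estimate $F(1)/F(\rho)=\det A$, where $A=(1-U)(1-\rho U)^{-1}$.

The identity
\[
\|(1-\rho U)g\|^2-\rho\|(1-U)g\|^2=(1-\rho)(\|g\|^2-\rho\|Ug\|^2)
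\]
shows that $\|A\|^2\le1/\rho$. Also $A=1-\eta^2U(1-\rho U)^{-1}$ and
$\|(1-\rho U)^{-1}\|\le\eta^{-2}$, so $\sigma_j(A)\le1+\sigma_j(U)$. By Lemma
\ref{lem-sv},
\[
\sum_j\ln^+\sigma_j(A)\le\sum_j\min\bigl(\eta^2,C(s/j)^2\bigr)\le C\eta s .
\]
The $j$-th smallest singular value of $A$ is at most $\mu_j/\eta^2$. This gives
the upper bound.

Every eigenvalue $\lambda$ of $U$ satisfies
$|1-\rho\lambda|\le(1+\eta|\lambda|)\max(|1-\lambda|,\eta)$. Therefore
\[
\ln|\det A|\ge-\eta\sum_\lambda|\lambda|-\sum_\lambda\ln^+\frac\eta{|1-\lambda|}.
\]
By Weyl's majorant theorem \cite[Theorem II.3.6]{Bh}, applied to $U$ and to
$(1-U)^{-1}$, the two sums are at most $\|U\|_1$ and $\Sigma(\eta)$. (The
invertibility of $1-U$ follows from \eqref{mu} below.)
\end{proof}

Since $\Sigma\ge0$ and $\eta$ is arbitrary, we already have
\begin{equation}\label{upper}
\ln|F(1)|\le o(s).
\end{equation}

\subsection{Upper bounds for $\Sigma$}

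Fix $\delta\in(0,1)$, let $L=(1+\delta)\ell$, and take $k$ from Lemma
\ref{lem-sat}. Constants may now depend on $\delta$. Put
\[
b=\tfrac12\min_{1\le j\le k}\dist{j\alpha},\qquad E=\{l>L:\dist{l\alpha}<b\}.
\]
Any two points of $E$ are more than $k$ apart, so Lemma \ref{lem-sat}(b)
applies to $E$.

Let $d_1\le d_2\le\cdots$ be the numbers $\dist{l\alpha}$, $1\le l\le L$, and
set $d_j=\frac12$ for $j>L$. Let $K_j$ consist of those $f\in K$ that vanish at
the sites $l\le L$ corresponding to $d_1,\dots,d_{j-1}$. Its codimension is at
most $j-1$. For $f\in K_j$,
\[
\re\langle f,(1-U)f\rangle=2\sum_l\sin^2(\pi l\alpha)|f(l)|^2
\ge8\min(d_j,b)^2\sum_{l\notin E}|f(l)|^2\ge c_1d_j^2\|f\|^2 .
\]
The min-max principle gives
\begin{equation}\label{mu}
\mu_j\ge c_1d_j^2 .
\end{equation}
Let $\eta<c_1/4$ and $\eta_1=\sqrt{\eta/c_1}$. Then
$\ln^+(\eta/\mu_j)\le2\ln^+(\eta_1/d_j)$, and this vanishes for $j>L$.

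Let $m\le L<m'$ be consecutive denominators of convergents of $\alpha$. Then
$m\to\infty$ as $s\to\infty$. We use the standard inequalities
\[
\dist{m\alpha}<\frac1{m'},\qquad
\dist{j\alpha}>\frac1{2m'}\quad(0<j<m'),\qquad
\dist{j\alpha}>\frac1{2m}\quad(0<j<m).
\]
Let $N(y)$ be the number of $l\le L$ with $\dist{l\alpha}\le y$. The second
inequality gives $N(y)\le4m'y$. The third, applied to at most $2L/m$ blocks of
$m$ consecutive integers, gives $N(y)\le8Ly+2L/m$. Therefore
\begin{equation}\label{crude}
\Sigma(\eta)\le2\int_0^{\eta_1}N(y)\frac{dy}y
\le16L\eta_1+\frac{4L}m\Bigl(1+\ln\frac{2mm'}L\Bigr).
\end{equation}

\medskip\noindent\textbf{The case $m'\le mL$.}
Here \eqref{crude} gives
\begin{equation}\label{case1}
\Sigma(\eta)\le16L\eta_1+o(s).
\end{equation}
This case occurs whenever $s$ is itself a large denominator $m_j$, since then
$L<s$ and hence $m'\le s\le5L$.

\medskip\noindent\textbf{The case $m'>mL$.}
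We assume $\beta<\infty$ and prove
\begin{equation}\label{case2}
\Sigma(\eta)\le\beta L+24L\eta_1+o(s).
\end{equation}
Replacing $U$ by $U^*$ if necessary, we may suppose that the fractional part
$\{m\alpha\}$ equals $\dist{m\alpha}$. For $l\le m'/2$, we have
$\dist{l\alpha}\ge1/(2m)$ if $m\nmid l$, and
$\{l\alpha\}=j\dist{m\alpha}<1/(2m)$ if $l=jm$. With $J=\lfloor L/m\rfloor$, it
follows that
\[
d_j=j\dist{m\alpha}\ge\frac j{2m'}\quad(j\le J),\qquad
d_j\ge\frac1{2m}\quad(j>J).
\]
Since $N(y)\le12Ly$ for $y\ge1/(2m)$, the indices $j>J$ contribute at most
$24L\eta_1$ to $\Sigma(\eta)$.

For $j\le J$, the square in \eqref{mu} would cost a factor $2$ in front of
$\beta$. To remove it, we rotate the weight by the angle $\theta=m^{-2}$. Put
\[
w(l)=\re\bigl(e^{i\theta}(1-q^l)\bigr)
=2\sin(\pi\{l\alpha\})\sin(\theta+\pi\{l\alpha\}).
\]
For large $m$ this function has three properties:
\begin{itemize}
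\item $w(l)\ge\theta\dist{l\alpha}$ for $l\le m'/2$, because there
$\{l\alpha\}\le1-1/(2m)$;
\item $w(l)\ge b^2$ for $l>L$, $l\notin E$;
\item $w(l)\ge\cos\theta-1\ge-\theta^2$ for all $l$.
\end{itemize}
So $w$ can be negative only at points $l\in E$ with $l>m'/2$. For these,
$l+1\notin E$ and $rf(l)=f(l+1)-\nabla f(l)$. Using $r^2\ge1/e$ and
\eqref{bern}, we obtain
\[
\sum_{l\in E,\ l>m'/2}|f(l)|^2\le6\sum_{l>L,\ l\notin E}|f(l)|^2
+\frac{12s}{m'}\|f\|^2 .
\]
Hence, for $f\in K_j$ with $j\le J$ and for large $m$,
\[
\sum_lw(l)|f(l)|^2\ge\theta d_j\sum_{l\notin E}|f(l)|^2
-\frac{12\theta^2s}{m'}\|f\|^2\ge\frac\theta{m'}(cj-12\theta s)\|f\|^2 .
\]
The left side is at most $\|f\|\,\|(1-U)f\|$. Thus $\mu_j\ge c/(m^2m')$ for all
$j\le J$, with at most $Cs/m^2$ exceptions. For the exceptions we use
\eqref{mu}. This yields
\[
\sum_{j\le J}\ln^+\frac\eta{\mu_j}
\le\frac Lm\ln(Cm^2m')+\frac{Cs}{m^2}\ln(Cm').
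\]
Since $\ln m'\le(\beta+o(1))m$, the estimate \eqref{case2} follows.

\medskip
Insert \eqref{case1} and \eqref{case2} into Lemma \ref{lem-red}, let
$\eta\to0$, and then let $\delta\to0$. We obtain
\begin{equation}\label{lower}
\ln|F(1)|\ge-\frac\beta4s-o(s)\quad(\beta<\infty),\qquad
\ln|F(1)|\ge-o(s)\quad(s=m_j).
\end{equation}

\subsection{A lower bound for $\Sigma$}

Suppose that $\beta>0$, and fix $0<\beta'<\beta$ and $\delta\in(0,1)$. There are
infinitely many pairs $m<m'$ of consecutive denominators with
$m'\ge e^{\beta'm}$. For such a pair take $s=m^2$, and let
$J=\lfloor(1-\delta)\ell/m\rfloor\le m$. If $g$ is supported on
$\{m,2m,\dots,Jm\}$, then
\[
\|(1-q^l)g\|\le\frac{2\pi m}{m'}\|g\|,\qquad
\|(1-P)g\|\le\sqrt m\,e^{-cm^2}\|g\|,
\]
the second by Lemma \ref{lem-sat}(a). For large $m$ the vectors $Pg$ therefore
form a $J$-dimensional subspace of $K$, on which
$\|(1-U)Pg\|\le Cme^{-\beta'm}\|Pg\|$. So $\mu_J\le Cme^{-\beta'm}$, and
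\[
\Sigma(\eta^2)\ge(1-\delta)\beta'\ell-o(s)
\]
along this sequence, for each fixed $\eta$. Recall that $\ell\to s/4$ as
$n\to\infty$. By Lemma \ref{lem-red}, and since $\eta,\delta,\beta'$ are
arbitrary,
\begin{equation}\label{dip}
\liminf_{s\to\infty}\ \frac1s\lim_{n\to\infty}\ln|F(1)|\le-\frac\beta4 .
\end{equation}
For $\beta=0$ this follows from \eqref{upper}. The theorem is now a consequence
of \eqref{RF}, \eqref{upper}, \eqref{lower} and \eqref{dip}. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec6}

Multiplying the basis vector of a diagram with $k$ boxes by $(-1)^k$ fixes
$\Psi$ and turns $H(\Delta)$ into $-H(-\Delta)$. So it suffices to treat
$\Delta=1$.

\medskip\noindent\textbf{The hard edge limit.}
In terms of Laguerre polynomials, the kernel of $P_n$ is
\[
P_n(x,y)=\frac1n\sum_{j<n}L_j(x/n)L_j(y/n)e^{-(x+y)/2n}.
\]
By the Mehler--Heine formula \cite[Theorem 8.1.3]{Sz}, it converges locally
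uniformly to $\int_0^1J_0(2\sqrt{xv})J_0(2\sqrt{yv})\,dv$. This is the kernel of
the projection $\mathcal H1_{[0,1]}\mathcal H$, where $\mathcal H$ is the
unitary Hankel transform with kernel $J_0(2\sqrt{xv})$. Projections that
converge weakly to a projection converge strongly. Likewise
$e_n=P_n(\cdot,0)$ converges weakly to the unit vector $\mathcal H1_{[0,1]}$,
and hence in norm. We may therefore pass to the limit in \eqref{series}.

Apply $\mathcal H$, and regard functions of $v=|X|^2/4$ as radial functions of
$X\in\mathbb R^2$. The limiting projection becomes multiplication by
$1_\Omega$, where $\Omega$ is the disc of radius $2$. Multiplication by
$e^{-\kappa x}$ becomes the Fourier multiplier $V_\kappa$ with symbol
$e^{-\kappa|\xi|^2}$. For $\re\kappa\ge0$, put
\[
U_\kappa=1_\Omega V_\kappa1_\Omega,\qquad e=|\Omega|^{-1/2}1_\Omega,\qquad
g_k(\kappa)=1-\langle e,U_\kappa^ke\rangle .
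\]
Then \eqref{limit1} and \eqref{series} give the exact formula
\begin{equation}\label{exact}
\mathcal A(t)=\exp\Bigl(-\frac1\kappa\sum_{k\ge1}\frac{g_k(\kappa)}{k(k+1)}\Bigr),
\qquad\kappa=-\frac{2i}t .
\end{equation}

\begin{lem}\label{lem-g}
For $\re\kappa\ge0$ and all $k\ge1$, we have $|g_k(\kappa)|\le C\sqrt{k|\kappa|}$.
For each fixed $k$, and for $\re\kappa,\re\kappa'\ge0$ with
$|\kappa|=|\kappa'|\le1$,
\begin{equation}\label{equi}
|g_k(\kappa)-g_k(\kappa')|\le C_k|\kappa|^{3/8}|\kappa-\kappa'|^{1/8}.
\end{equation}
\end{lem}

\begin{proof}
If $f$ is supported in $\Omega$, then
$(1-U_\kappa^j)f=\sum_{i<j}U_\kappa^i1_\Omega(1-V_\kappa)f$. Using this twice, we get
\begin{multline}\label{tele}
\langle f,(1-U_\kappa^k)f\rangle=k\langle f,(1-V_\kappa)f\rangle\\
-\sum_{0\le i<j<k}\langle(1-V_{\bar\kappa})f,\ U_\kappa^i1_\Omega(1-V_\kappa)f\rangle .
\end{multline}
We shall also use
$|e^{-\kappa x}-e^{-\kappa'x}|\le\min(2,|\kappa-\kappa'|x)$ for $x\ge0$.

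The first claim is trivial if $w=\sqrt{k|\kappa|}\ge1$. If $w<1$, cut $e$ off
smoothly within distance $w$ of $\partial\Omega$. This gives $e=\psi+\chi$, with
both terms supported in $\Omega$, and
\[
\|\chi\|^2\le Cw,\qquad\|\psi\|_{H^1}^2\le Cw^{-1},\qquad
\|\psi\|_{H^2}^2\le Cw^{-3}.
\]
Hence $k\|(1-V_\kappa)\psi\|\le C\sqrt w$ and
$k|\langle\psi,(1-V_\kappa)\psi\rangle|\le Cw$, and the same holds for
$\bar\kappa$. By \eqref{tele}, $|\langle\psi,(1-U_\kappa^k)\psi\rangle|\le Cw$.
Moreover $(1-U_\kappa^k)\psi$ and $(1-U_{\bar\kappa}^k)\psi$ have norm at most
$C\sqrt w$. So the three terms of $g_k$ that involve $\chi$ are also $O(w)$.

For the second claim, the bound $|\hat e(\xi)|\le C|\xi|^{-3/2}$ gives
\begin{gather*}
\|(V_\kappa-V_{\kappa'})e\|\le C|\kappa-\kappa'|^{1/4},\qquad
|\langle e,(V_\kappa-V_{\kappa'})e\rangle|\le C|\kappa-\kappa'|^{1/2},\\
\|(1-V_\kappa)e\|\le C|\kappa|^{1/4},\qquad
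\|(1-V_\kappa)e\|_{H^{1/4}}\le C|\kappa|^{1/8}.
\end{gather*}
Multiplication by $1_\Omega$ is bounded on $H^a(\mathbb R^2)$ for
$0\le a<\frac12$ \cite{Str}, and $V_\kappa$ is a contraction on these spaces.
Also $\|(V_\kappa-V_{\kappa'})f\|\le C|\kappa-\kappa'|^{1/8}\|f\|_{H^{1/4}}$.
Now take $f=e$ in \eqref{tele}, and change $\kappa$ to $\kappa'$ in one factor
at a time. Since $|\kappa-\kappa'|\le2|\kappa|$, each change is bounded by the
right side of \eqref{equi}.
\end{proof}

\noindent\textbf{Positive $\kappa$.}
In this case $V_\kappa$ is the heat semigroup. Let $Y_0=0,Y_1,\dots$ be a planar
random walk whose steps are centered Gaussian with covariance $2I$. Then
\[
|\Omega|\,g_k(\kappa)=|\Omega|-\mathbb E\Bigl|\bigcap_{j=0}^k(\Omega-\sqrt\kappa\,Y_j)\Bigr| .
\]
For fixed $Y_j$, the area removed from $\Omega$ is at most
$4\sqrt\kappa\sum_j|Y_j|$. As $\kappa\to0$, it equals
$\sqrt\kappa\int_{\partial\Omega}\max_j(Y_j\cdot\mathbf n)+o(\sqrt\kappa)$, where
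$\mathbf n$ is the outer normal. Kac's formula \cite{Kac} states that a real
random walk $X_j$ with $X_0=0$ and integrable steps satisfies
\[
\mathbb E\max_{0\le j\le k}X_j=\sum_{j=1}^k\frac{\mathbb EX_j^+}j .
\]
Here $\mathbb E(Y_j\cdot\mathbf n)^+=\sqrt{j/\pi}$ and
$|\partial\Omega|=|\Omega|=4\pi$. By dominated convergence,
\begin{equation}\label{gk}
\lim_{\varrho\to0^+}\frac{g_k(\varrho z)}{\sqrt\varrho}
=\sqrt{\frac z\pi}\ \sum_{j=1}^kj^{-1/2}
\end{equation}
for $z>0$.

\medskip\noindent\textbf{Passage to real time.}
The functions $z\mapsto g_k(\varrho z)/\sqrt\varrho$ are holomorphic in
$\re z>0$, and are locally bounded uniformly in $\varrho$ by Lemma \ref{lem-g}.
By Vitali's theorem, \eqref{gk} holds for $\re z>0$. By \eqref{equi}, these
functions are equicontinuous on the closed half circle $|z|=1$, $\re z\ge0$.
Hence \eqref{gk} holds at $z=-i$ as well.

The bound $|g_k(\kappa)|\le C\sqrt{k|\kappa|}$ allows us to take the limit
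termwise in \eqref{exact}. Since
\[
\sum_{k\ge1}\frac1{k(k+1)}\sum_{j\le k}j^{-1/2}=\sum_{j\ge1}j^{-3/2}=\zeta(3/2),
\]
the exponent in \eqref{exact} is
\[
-\frac{\zeta(3/2)}{\sqrt{\pi\kappa}}\bigl(1+o(1)\bigr)
=-\zeta(3/2)\,e^{i\pi/4}\sqrt{\frac t{2\pi}}\,\bigl(1+o(1)\bigr).
\]
Twice its real part is $\ln\mathcal R(t)$, and the theorem follows. \qed

\end{document}
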